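\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
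\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\etabar}{\overline{\eta}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Superrigidity of abelian schemes over mod $p$ Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a characteristic $p$ analogue of the Margulis--Satake description of abelian schemes over a Shimura variety of higher rank. Let $S$ be the good reduction, at an odd prime, of an irreducible Shimura variety of Hodge type and real rank at least two. If a morphism from $S$ to a Siegel modular variety meets the ordinary locus, we show that its graph is a component of the reduction of a special subvariety. Under a condition on the prime, which is automatic when there is no compact factor, we show that every abelian scheme over $S$ has a power that comes from characteristic $0$ up to isogeny. In particular, for $g\geq 2$ every abelian scheme over $\sA_{g,\overline{\bF}_p}$ becomes isogenous, on a finite \'etale cover, to a power of the universal one times a constant one.
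\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\cS=\Gamma\backslash\cD^+$ be an irreducible Shimura variety of real rank at least two. Margulis's superrigidity theorem (\cite{Mar91}) says that every complex representation of $\Gamma$ is algebraic on a subgroup of finite index. As a result, every family of abelian varieties over $\cS$ comes from group theory. Its period map is totally geodesic, and the representations that can occur were listed by Satake (\cite{Sat65}, see also \cite{Del79,Mok89}). This is a model for Farb's principle that morphisms between moduli spaces should come from known constructions. Farb asks in particular for all the ways of attaching an abelian variety to the objects of a given moduli space. He works over $\bC$, and suggests exploring other ground fields (\cite[\S1, \S4.1]{Far23}).

This paper concerns the reduction $S$ of $\cS$ modulo $p$. Three phenomena stand in the way of a similar description. First, morphisms need not lift to characteristic $0$, as Frobenius shows. Second, an abelian scheme can vary inside a single isogeny class (\cite{MB81}). Third, and most seriously, Satake's restrictions come from Hodge theory, and they fail for general bases in characteristic $p$. B\"ultel has constructed abelian schemes whose monodromy involves any prescribed semisimple group (\cite{Bul05}).

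The first two phenomena only affect the formulation. The graph of Frobenius is a component of the reduction of a Hecke correspondence, so we should allow correspondences. Outside the ordinary locus we should also allow isogenies. Call an abelian scheme over a finite \'etale cover of $\cS$ a \textbf{Kuga family} if it comes from a morphism of Shimura data (Definition~\ref{def:kuga}). The question then takes the following form.

\begin{problem}[Superrigidity in characteristic $p$]\label{prob}
Let $S$ be as above.
\begin{enumerate}
\item\label{prob1} Is every morphism from $S$ to a Siegel modular variety that meets the ordinary locus given by a special correspondence?
\item\label{prob2} Does every abelian scheme over $S$ come from a Kuga family, up to isogeny and taking powers?
\end{enumerate}
\end{problem}

For Shimura varieties of Hodge type, we answer (\ref{prob1}) affirmatively at every odd prime of hyperspecial level. We answer (\ref{prob2}) affirmatively at those among these primes which do not mix compact and non-compact factors.

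\subsection{Main results I: morphisms and lifting}
Let $p$ be odd, let $v$ be a place of $\Qbar$ above $p$, and let $\bF$ be its residue field. Let $(G,\cD)$ be a Shimura datum of Hodge type such that $G^{\ad}$ is $\bQ$-simple and has real rank at least two. Let $\cS$ be a connected component of the Shimura variety at a neat level that is hyperspecial at $p$. Let $S/\bF$ be its reduction, and let $A$ be the universal abelian scheme. For Hilbert modular surfaces and Siegel threefolds we use the usual data and principal level structures. See Setup~\ref{setup} for details.

We write $\sA_h$ for the moduli scheme of $h$-dimensional abelian schemes with a polarization of any fixed degree and a full level $N$ structure, where $N\geq3$ is prime to $p$. Its fiber over $\Qbar$ is $\cA_h$. In the following statements, $S'$ is any connected finite \'etale cover of $S$, and $\etabar$ is a geometric generic point.

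\begin{theorem}[Superrigidity of generically ordinary morphisms]\label{thm:A}
Let $f:S'\to\sA_{h,\bF}$ be a morphism whose image meets the ordinary locus. Then there is a special subvariety $\cZ\subseteq\cS\times\cA_h$, finite over $\cS$, such that the image of $S'$ in $S\times\sA_{h,\bF}$ is an irreducible component of the reduction of $\cZ$.
\end{theorem}

There is no restriction on $h$, and $f$ may be inseparable.

To treat all Newton polygons, write $G^{\ad}=\Res_{F/\bQ}G'$ with $F$ totally real and $G'$ absolutely simple. Let $\Sigma\subseteq\Hom(F,\Qbar)$ be the set of real places at which $G'$ is non-compact. We call $v$ \textbf{unmixed} if $\Sigma$ is stable under the decomposition group of $v$. This holds in each of the following cases:
\begin{itemize}
\item $G^{\ad}_{\bR}$ has no compact factor, for instance when $\cS$ is not compact;
\item $p$ splits completely in $F$;
\item $A$ has an ordinary fiber over $S$ (see Corollary~\ref{cor:width}).
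\end{itemize}

\begin{theorem}[Superrigidity of abelian schemes]\label{thm:B}
Suppose that $v$ is unmixed, and let $B$ be any abelian scheme over $S'$. Then for some $m\geq1$, the abelian variety $B_{\etabar}^m$ is isogenous to the reduction of a Kuga family.
\end{theorem}

When $v$ is not unmixed, we do not settle Problem~\ref{prob}(\ref{prob2}). We then obtain the conclusion only for those $B$ whose monodromy satisfies Satake's condition (Theorem~\ref{thm:lift}).

\begin{example}
Let $E$ be a supersingular elliptic curve. The subgroups $\alpha_p\subseteq E^{n+1}$ are parametrized by $\bP^n$, and the quotients form a family with non-constant moduli (\cite{MB81}). Restrict it along an embedding $S\subseteq\bP^n$. We get a non-isotrivial abelian scheme over $S$ with trivial $\ell$-adic monodromy, which cannot happen in characteristic $0$. This is the reason for the ordinarity in Theorem~\ref{thm:A} and for the isogeny in Theorem~\ref{thm:B}. See \cite{Che26} for more on such families.
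\end{example}

\subsection{Main results II: classification}
In the absence of compact factors, very few abelian schemes exist.

\begin{theorem}\label{thm:C}
Suppose that $G^{\ad}_{\bR}$ has no compact factor. Consider the simple factors of $B_{\etabar}$ that are not isogenous to an abelian variety defined over $\bF$, where $B$ runs over all abelian schemes on all $S'$. They form finitely many isogeny classes, and their number is at most the absolute rank of $G^{\ad}$.
\end{theorem}

\begin{corollary}\label{cor:D}
Let $B$ be an abelian scheme over $S$.
\begin{enumerate}
\item Suppose that $S$ is a Siegel modular variety of genus at least $2$, or a Hilbert modular variety of dimension at least $2$. Then over a finite \'etale cover, $B$ is isogenous to $A^r\times C$ for some $r\geq0$ and some abelian variety $C$ over $\bF$.
\item Suppose that $S$ is a GSpin Shimura variety of signature $(n,2)$ with $n\geq4$. Then over a finite \'etale cover, $B$ is isogenous to the product of a constant abelian scheme and of isogeny factors of the Kuga--Satake abelian scheme.
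\end{enumerate}
\end{corollary}

\subsection{Proof strategies}
The main ingredients are:
\begin{enumerate}
\item Margulis's superrigidity theorem (\cite{Mar91}),
\item special lifts of $\mu$-ordinary points (\cite{Wor13,SZ21}),
\item the Shimura--Taniyama formula (\cite{Tat69}),
\item the isogeny theorem over finitely generated fields (\cite{Zar14}).
\end{enumerate}

We first move superrigidity to characteristic $p$. Specialization of fundamental groups does not see covers that are wild at the boundary. We avoid them by cutting $S$ down to a projective surface. In the two cases where this is impossible, we prove that there are no wild covers. It follows that each constituent of $V_\ell B$ is, up to a constant twist, given by an algebraic representation $U$ of the simply connected cover of $G^{\ad}$.

Next we need Satake's condition. It says that the weights of the Hodge cocharacter $\mu$ on each Galois conjugate of $U$ lie in an interval of length one. There is no Hodge structure on $B$, but its slopes lie in $[0,1]$. At a $\mu$-ordinary point of $S$, this bounds the average of the lengths over the decomposition group. At an unmixed place, the lengths being averaged are either all zero or all positive integers. So each of them is at most one.

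We then choose a CM type that matches the constant twist, and use it to build a Kuga family from $U$. Its reduction shares a constituent with $B$, and the isogeny theorem gives Theorem~\ref{thm:B}. When $B$ is generically ordinary, we also lift the endomorphisms, the polarization and the isogeny. This gives Theorem~\ref{thm:A}.

\subsubsection{Comparison with earlier work}
The use of slopes to restrict monodromy representations goes back to Zarhin (\cite{Zar84}), see also Pink (\cite{Pin98}). Twisting by CM types to obtain abelian schemes is due to Shimura and Deligne (\cite[\S2.3]{Del79}). Choosing a CM type with prescribed slopes is the device of Honda--Tate theory (\cite{Tat69}).

When $A\times B$ is generically ordinary, Theorem~\ref{thm:A} is what the characteristic $p$ Mumford--Tate conjecture of Chai and Jiang (\cite{Cha03,Jia23}) predicts, once the monodromy of $B$ is known. Jiang proved that conjecture for subvarieties of products of GSpin Shimura varieties. We do not assume the conjecture, and our target is an arbitrary $\sA_h$. In \S\ref{sub:reduction} and \S\ref{sub:endo} we use a technique of \cite[\S4]{Jia23}: a monodromy group is compared with a Mumford--Tate group at a CM lift of a closed point, treating the adjoint group and the center separately.

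\subsection{Organization of the paper}
In \S\ref{sec:prelim} we fix the setup and recall facts on special points. In \S\ref{sec:mono} we determine the monodromy of an abelian scheme over $S$ and prove the slope bound. In \S\ref{sec:constr} we construct the Kuga families. In \S\ref{sec:proofs} we deduce the main results. Appendix~\ref{app} treats ramification along the boundary.

\subsection{Notations and conventions}
Throughout, $p$ is an odd prime, $q$ is a power of $p$, and $\ell\neq p$ is a prime.
\begin{itemize}
\item (Embeddings) We view $\Qbar$ inside $\bC$, and fix a valuation $v$ of $\Qbar$ above $p$ and an embedding $\Qbar\subseteq\Qbar_\ell$. We put $\cG=\Gal(\Qbar/\bQ)$. We write $\cG_v$ for the decomposition group and $\iota$ for complex conjugation.
\item (Averages) For a locally constant function $\phi:\cG\to\bQ$, we put $\phi^\natural(\sigma)=\int_{\cG_v}\phi(\tau\sigma)\,d\tau$, where $d\tau$ is the Haar probability measure.
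\item (Hodge structures) We use homology. The Hodge cocharacter of an abelian variety acts on $H_1$ with weights $0$ and $1$, and with weight $1$ on the Lie algebra.
\item (Slopes) The \textbf{slope function} of a Weil $q$-number $\pi$ is $\sigma\mapsto v(\sigma\pi)/v(q)$. It takes values in $[0,1]$, and its values at $\sigma$ and $\iota\sigma$ add up to $1$. By Kronecker's theorem, it determines $\pi$ up to a root of unity.
\item (Reductions) The reduction of a subvariety is the special fiber of its Zariski closure in the integral model. If nonempty, it is equidimensional of the same dimension.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Shimura varieties and their integral models}

\begin{setup}\label{setup}
Let $(G,\cD)$ be a Shimura datum of Hodge type, with $G^{\ad}$ simple over $\bQ$ and of real rank at least two. Fix a sufficiently small neat level that is hyperspecial at $p$. Let $\sS$ be a geometrically connected component of the integral canonical model (\cite{Kis10}), defined over the valuation ring of $v$ in a number field. Put $\cS=\sS_{\Qbar}$ and $S=\sS_{\bF}$. We assume one of the following:
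\begin{enumerate}
\item[(i)] the Baily--Borel boundary of $\cS$ is empty or has codimension at least $3$;
\item[(ii)] $\sS$ is a Hilbert modular surface or a Siegel threefold, with principal level structure.
\end{enumerate}
\end{setup}

The only adjoint groups for which (i) fails are those in (ii). So the last assumption only fixes a choice of datum and level for these groups.

By \cite[Corollary 4.1.11, Theorem 5.2.11]{MP19}, the smooth variety $S$ is connected, and $\sS$ is open in a projective scheme $\sS^*$ whose boundary is a union of flat strata extending the Baily--Borel strata. Write $\cS(\bC)=\Gamma\backslash\cD^+$, and let $\tG$ be the simply connected cover of $G^{\ad}$.

The scheme $\sS$ carries an abelian scheme $A$, whose $\ell$-adic monodromy takes values in $G(\bQ_\ell)$. Projecting to the adjoint group gives a homomorphism
$$a:\pi_1(\sS)\longrightarrow G^{\ad}(\bQ_\ell),$$
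which restricts to the natural map on $\Gamma$. It is well defined up to conjugation, and we omit base points.

\subsection{Kuga families}

\begin{defn}\label{def:kuga}
An abelian scheme $\cB$ over a connected finite \'etale cover $\cS'$ of $\cS$ is a \textbf{Kuga family} if the projection from the generic Mumford--Tate group of $A\times\cB$ onto $G^{\ad}$ has central kernel.
\end{defn}

Kuga families are stable under isogenies, products, isogeny factors and passage to further covers.

\begin{lemma}\label{lm:special}
Let $\cB$ be a Kuga family of dimension $h$, with a polarization and a level structure. Then the image of $\cS'\to\cS\times\cA_h$ is a special subvariety, finite over $\cS$.
\end{lemma}
\begin{proof}
The image is closed and finite over $\cS$, because $\cS'\to\cS$ is finite. It lies in the special subvariety defined by the generic Mumford--Tate group of $A\times\cB$. This group has adjoint group $G^{\ad}$, so that special subvariety has dimension $\dim\cS$. The two are therefore equal.
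\end{proof}

Let $\Omega$ be an algebraic closure of $\Qbar(\cS)$. The generic point of $S$ defines a valuation of $\Qbar(\cS)$ extending $v$. Extend it to $\Omega$, and let $\cO$ be the valuation ring. Its closed point $\etabar$ is a geometric generic point of $S$. We always equip a cover $\cS'$ with a lift of $\Spec\Omega\to\cS$. If $\cB_\Omega$ extends to an abelian scheme over $\cO$, we call the fiber at $\etabar$ the \textbf{reduction} of $\cB$.

\subsection{Special points}
We use the theory of complex multiplication in the following form (\cite{ST68}, \cite[Lemme 5]{Tat69}).

\begin{theorem}[Shimura--Taniyama]\label{thm:ST}
Let $C$ be an abelian variety over $\Qbar$ whose Hodge structure factors through a $\bQ$-torus $T\subseteq\GL(H_1(C,\bQ))$. Let $\mu$ be its Hodge cocharacter, and let $\nu$ be the average of the $\cG_v$-orbit of $\mu$. Over a sufficiently large number field, with residue field $\bF_q$ at $v$, the following hold. The variety $C$ has good reduction at $v$, the Galois group acts on $V_\ell C$ through $T(\bQ_\ell)$, and Frobenius acts as an element $\gamma\in T(\bQ)$ with
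$$v(\chi(\gamma))=\langle\chi,\nu\rangle\, v(q)\qquad\text{for all }\chi\in X^*(T).$$
\end{theorem}

In particular, the function $\sigma\mapsto v(\sigma(\chi(\gamma)))/v(q)$ is $\phi^\natural$, where $\phi(\sigma)=\langle\sigma\chi,\mu\rangle$.

\begin{lemma}\label{lm:chamber}
There is a dense open subset of $S$ in which every $\bF$-point $x$ has the following property. It lifts to a special point $\tilde x\in\cS(\Qbar)$, given by some $h_x\in\cD^+$ that factors through a maximal $\bQ$-torus $T\subseteq G$, and all $\cG_v$-conjugates of the Hodge cocharacter $\mu\in X_*(T)$ lie in one closed Weyl chamber.
\end{lemma}
\begin{proof}
The $\mu$-ordinary locus is open and dense (\cite{Wor13}), and each of its points lifts to a special point (\cite[Theorem 1.1]{SZ21}). The Newton cocharacter of the reduction of a special point is the average $\nu$ of the $\tau\mu$, for $\tau\in\cG_v$ (see \cite[\S3]{Lee18}). Choose a Weyl chamber for which $\nu$ is dominant. Being $\mu$-ordinary means that $\nu$ is also the average of the dominant representatives $(\tau\mu)_{\mathrm{dom}}$. Each difference $(\tau\mu)_{\mathrm{dom}}-\tau\mu$ is a sum of positive coroots, and these differences average to zero. So they all vanish.
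\end{proof}

The image $T^{\ad}$ of $T$ in $G^{\ad}$ centralizes $h_x$, so it is compact over $\bR$. Hence $\iota$ acts on $X^*(T^{\ad})$ by $-1$. The tori $T$ and $T^{\ad}$ split over CM fields.

\section{Monodromy of abelian schemes}\label{sec:mono}

In this section and the next, $B$ is an abelian scheme over $S$, and $B_0$ is a simple abelian subvariety of $B_{\etabar}$. Choose a finite field $\bF_q$ over which $S$ and $B$ are defined. Let $S_0$ be the model of $S$, let $L$ be its function field, and let $\Gal_L$ be the absolute Galois group of $L$.

We will use the theorem of Tate, Zarhin and Mori (see \cite{Zar14}): for abelian varieties over a finitely generated field of characteristic $p$, the modules $V_\ell$ are semisimple, and $\Hom\otimes\,\bQ_\ell$ is the space of Galois equivariant maps between them.

\subsection{Specialization of fundamental groups}

\begin{proposition}\label{prop:sp}
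Let $P$ be the image of $\pi_1(S)$ in $G^{\ad}(\bQ_\ell)\times\GL(V_\ell B)$. There is a homomorphism $\Gamma\to P$ with dense image whose first component is the natural map, up to conjugation. In particular, $a(\pi_1(S))$ is Zariski dense in $G^{\ad}$.
\end{proposition}
\begin{proof}
Suppose first that we are in case (i) of Setup~\ref{setup}. Since $P$ is a compact $\ell$-adic Lie group, its Frattini subgroup is open (\cite[\S10.6]{Ser97}). Let $S_1\to S$ be the corresponding connected finite \'etale cover.

Embed $\sS^*$ in a projective space. Let $\Lambda$ be a general linear subspace over $\bF$ of codimension $\dim S-2$. It misses the boundary of $S$, which has dimension at most $\dim S-3$. By Bertini's theorems (\cite[Th\'eor\`eme 6.3]{Jou83}), it meets $S$ transversally in a projective surface $Y$ whose preimage in $S_1$ is irreducible. Thus $\pi_1(Y)$ surjects onto the Frattini quotient of $P$, and hence onto $P$.

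The lifts of $\Lambda$ to $\Qbar$ are Zariski dense in the Grassmannian. Each lift cuts out a smooth projective relative surface $\sY\subseteq\sS$ with special fiber $Y$. For a general lift, the map $\pi_1(\sY(\bC))\to\Gamma$ is an isomorphism, by the Lefschetz theorem for smooth quasi-projective varieties (\cite[Part II, \S1.2]{GM88}). The specialization map $\pi_1(\sY_{\Qbar})\to\pi_1(Y)$ is surjective (\cite[Expos\'e X]{SGA1}). So the composite
$$\Gamma\simeq\pi_1(\sY(\bC))\longrightarrow\pi_1(Y)\longrightarrow P$$
has dense image. Its first component is the natural map, because $a$ is defined on all of $\sS$.

In case (ii), $\sS$ is the complement of a relative normal crossings divisor in a smooth projective scheme, and every finite \'etale cover of $S$ is tame (Proposition~\ref{prop:tame}). The tame specialization theorem (\cite[Expos\'e XIII]{SGA1}, \cite[Appendix A]{LO10}) then gives a surjection $\pi_1(\cS)\to\pi_1(S)$ compatible with $a$.

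The last assertion follows from the Borel density theorem.
\end{proof}

\subsection{Representations of type $U$}
Let $\rho:\tG_{\Qbar}\to\GL(U)$ be an irreducible representation. It induces a homomorphism $\overline\rho:G^{\ad}_{\Qbar}\to\PGL(U)$.

\begin{defn}
A continuous representation $r$ of an open subgroup of $\Gal_L$ on $U\otimes\Qbar_\ell$ is \textbf{of type $U$} if its projectivization is $\overline\rho\circ a$ and $\det r$ factors through $\Gal(\bF/\bF_q)$.
\end{defn}

By Proposition~\ref{prop:sp}, such an $r$ is irreducible on every open subgroup.

\begin{lemma}\label{lm:compare}
Let $r$ and $r'$ be of type $U$. If $\det r$ and $\det r'$ agree on a positive power of the Frobenius of $\bF_q$, then $r=r'$ on an open subgroup.
\end{lemma}
\begin{proof}
On an open subgroup we have $r'=\epsilon\otimes r$ for a character $\epsilon$, and $\det r=\det r'$. So $\epsilon^{\dim U}=1$.
\end{proof}

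\begin{proposition}\label{prop:type}
For some irreducible $U$, the space $V_\ell B_0\otimes\Qbar_\ell$ contains a representation $r$ of type $U$.
\end{proposition}
\begin{proof}
Let $M$ and $M^{\mathrm{geo}}$ be the neutral components of the Zariski closures of $\pi_1(S_0)$ and $\pi_1(S)$ in $G^{\ad}\times\GL(V_\ell B)$, taken over $\Qbar_\ell$.

Margulis's theorem (\cite[Chapter VIII, Theorem B]{Mar91}) says that a representation of an arithmetic subgroup of $\tG(\bQ)$, over a field of characteristic $0$, agrees with an algebraic representation of $\tG$ on a subgroup of finite index. Apply it to the homomorphism of Proposition~\ref{prop:sp}. We find that $M^{\mathrm{geo}}$ is the image of a homomorphism
$$\tG\longrightarrow G^{\ad}\times\GL(V_\ell B)$$
whose first component is the natural one.

The group $M$ is reductive, since $V_\ell(A\times B)$ is semisimple. Its subgroup $M^{\mathrm{geo}}$ is normal and semisimple, with commutative quotient. So $M=M^{\mathrm{geo}}\cdot Z$, where $Z$ is the center of $M$. The image of $Z$ in $G^{\ad}$ is central, hence trivial.

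The subspace $V_\ell B_0\otimes\Qbar_\ell$ is stable under $M$. Choose an irreducible $M$-submodule of it. The group $Z$ acts on it by scalars, so it is an irreducible representation $U\otimes\Qbar_\ell$ of $\tG$. Moreover $M$ acts on its projectivization through $M\to G^{\ad}$ and $\overline\rho$. The determinant is trivial on $M^{\mathrm{geo}}$. Thus a small enough open subgroup of $\Gal_L$ acts by a representation of type $U$.
\end{proof}

\subsection{Slopes and widths}\label{sub:slopes}
Fix $U$ and $r$ as in Proposition~\ref{prop:type}. Fix $x$, $\tilde x$, $T$ and $\mu$ as in Lemma~\ref{lm:chamber}. If $B$ is generically ordinary, we choose $x$ such that $B_x$ is ordinary.

Let $U=\bigoplus_\beta U_\beta$ be the weight decomposition, where $\beta\in X^*(T^{\ad})\otimes\bQ$. For $\sigma\in\cG$, the conjugate $U^\sigma$ has weights $\sigma\beta$. Define functions on $\cG$ by
$$h_\beta(\sigma)=\langle\sigma\beta,\mu\rangle-\min_{\beta'}\,\langle\sigma\beta',\mu\rangle,\qquad w(\sigma)=\max_\beta h_\beta(\sigma).$$
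They take values in $\bZ_{\geq0}$, because two weights of $U$ differ by an element of the root lattice. Since $\iota$ acts on weights by $-1$, we have
\begin{equation}\label{eq:conj}
w(\iota\sigma)=w(\sigma),\qquad h_\beta(\sigma)+h_\beta(\iota\sigma)=w(\sigma).
\end{equation}
We call $w$ the \textbf{width} of $U$. The inequality $w\leq1$ is \textbf{Satake's condition}.

We may enlarge $q$ freely. By Theorem~\ref{thm:ST}, we can assume that $a$ sends the $q$-Frobenius at $x$ to an element $\gamma\in T^{\ad}(\bQ)$. We can also assume that $r$ is defined on this Frobenius. It then acts on each $U_\beta$ by a scalar $\pi_\beta$, and
\begin{equation}\label{eq:ratio}
\pi_\beta/\pi_{\beta'}=(\beta-\beta')(\gamma).
\end{equation}
The $\pi_\beta$ are Frobenius eigenvalues of $B_x$, so they are Weil $q$-numbers. Let $s_\beta$ be the slope function of $\pi_\beta$, and put $c=\min_\beta s_\beta$.

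\begin{proposition}\label{prop:slope}
For all $\beta$ and $\sigma$ we have
$$s_\beta=h_\beta^\natural+c,\qquad 0\leq c\leq 1-w^\natural,\qquad c(\sigma)+c(\iota\sigma)=1-w^\natural(\sigma).$$
In particular $w^\natural\leq1$.
\end{proposition}
\begin{proof}
By \eqref{eq:ratio} and Theorem~\ref{thm:ST},
\begin{equation}\label{eq:diff}
s_\beta-s_{\beta'}=h_\beta^\natural-h_{\beta'}^\natural.
\end{equation}
Fix $\sigma$. Let $\sigma\beta_+$ and $\sigma\beta_-$ be the highest and the lowest weight of $U^\sigma$ for the chamber of Lemma~\ref{lm:chamber}. For $\tau\in\cG_v$ we have $\langle\tau\sigma\beta,\mu\rangle=\langle\sigma\beta,\tau^{-1}\mu\rangle$, and $\tau^{-1}\mu$ is dominant. So this number is largest at $\beta_+$ and smallest at $\beta_-$, for every $\tau$. Hence
$$h_{\beta_-}^\natural(\sigma)=0,\qquad h_{\beta_+}^\natural(\sigma)=w^\natural(\sigma).$$
By \eqref{eq:diff}, we get $c(\sigma)=s_{\beta_-}(\sigma)$ and $s_\beta(\sigma)=h_\beta^\natural(\sigma)+c(\sigma)$. Thus $\max_\beta s_\beta=w^\natural+c$. The inequalities follow from $0\leq s_\beta\leq1$. The last identity follows from $s_\beta(\iota\sigma)=1-s_\beta(\sigma)$.
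\end{proof}

\begin{corollary}\label{cor:width}
The following are true:
\begin{enumerate}
\item If $v$ is unmixed, then $w\leq1$.
\item If $B$ is generically ordinary and $U$ is nontrivial, then $v$ is unmixed.
\end{enumerate}
In particular, $w\leq 1$ whenever $B$ is generically ordinary.
\end{corollary}
\begin{proof}
(1) The simple factors of $G^{\ad}_{\Qbar}$ are indexed by $\Hom(F,\Qbar)$, and $\mu$ is nontrivial exactly on those in $\Sigma$. So $w(\sigma)>0$ if and only if $U^\sigma$ is nontrivial on some factor in $\Sigma$. Since $\Sigma$ is $\cG_v$-stable, $w$ either vanishes on the coset $\cG_v\sigma$ or is at least $1$ on all of it. In the second case, $w^\natural(\sigma)\leq1$ forces $w=1$ on the coset.

(2) Let $\alpha$ be a root that is positive for the chamber of Lemma~\ref{lm:chamber}. The group $\cG$ permutes the simple factors transitively, so some $U^\sigma$ is nontrivial on the factor containing $\alpha$. Then $\alpha=\sigma\beta-\sigma\beta'$ for two weights $\beta,\beta'$ of $U$. By \eqref{eq:diff}, the average of $\langle\alpha,\tau\mu\rangle$ over $\tau\in\cG_v$ is $s_\beta(\sigma)-s_{\beta'}(\sigma)$. This is an integer, because $B_x$ is ordinary.

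Each $\langle\alpha,\tau\mu\rangle$ is $0$ or $1$, since $\tau\mu$ is dominant and minuscule. So it does not depend on $\tau$. Therefore $\cG_v$ fixes the image of $\mu$ in $T^{\ad}$, and it preserves $\Sigma$.
\end{proof}

Taking $B=A$ in (2) shows that $v$ is unmixed if $A$ has an ordinary fiber over $S$.

\section{Construction of Kuga families}\label{sec:constr}

We keep the notation of \S\ref{sub:slopes}. The aim of this section is the following theorem, in which $v$ is arbitrary.

\begin{theorem}\label{thm:lift}
Suppose that $w\leq1$. Then there is a Kuga family $\cB$ whose reduction $B'$ exists and is isogenous to a positive power of $B_0$. If $B$ is generically ordinary, then moreover $\End^0(\cB_\Omega)=\End^0(B')$.
\end{theorem}

\subsection{CM types}
Choose a CM field $K\subseteq\Qbar$, Galois over $\bQ$, that splits $T$ and contains every $\pi_\beta$. All the functions of \S\ref{sub:slopes} factor through $\Gal(K/\bQ)$. Let $D\subseteq\Gal(K/\bQ)$ be the image of $\cG_v$.

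By adjoining an imaginary quadratic field in which $p$ splits, we arrange that $\iota\notin D$. By adjoining roots of unity, we make $|D|$ so divisible that $|D|\cdot c$ takes integer values.

\begin{lemma}\label{lm:cmtype}
There are functions $t_\beta:\Gal(K/\bQ)\to\{0,1\}$ such that
$$t_\beta-t_{\beta'}=h_\beta-h_{\beta'},\qquad t_\beta(\sigma)+t_\beta(\iota\sigma)=1,\qquad t_\beta^\natural=s_\beta.$$
\end{lemma}
\begin{proof}
We construct a function $e:\Gal(K/\bQ)\to\{0,1\}$ with
$$e(\sigma)+e(\iota\sigma)=1-w(\sigma),\qquad e^\natural=c.$$
Since $\iota$ is central and not in $D$, the cosets of $D$ come in pairs $D\sigma$, $D\iota\sigma$. Pick one coset $D\sigma$ from each pair. As $w\leq1$, the function $w$ vanishes at exactly $|D|(1-w^\natural(\sigma))$ of its elements. By Proposition~\ref{prop:slope}, this number is at least $|D|c(\sigma)$.

Let $e=1$ at $|D|c(\sigma)$ of these elements, and let $e=0$ on the rest of $D\sigma$. Define $e$ on $D\iota\sigma$ by the first required identity. Its average there is $1-w^\natural(\sigma)-c(\sigma)=c(\iota\sigma)$, as required.

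Now put $t_\beta=h_\beta+e$. Where $w=1$ we have $e=0$, and where $w=0$ we have $h_\beta=0$. So $t_\beta$ takes values in $\{0,1\}$. The three identities follow from \eqref{eq:conj} and Proposition~\ref{prop:slope}.
\end{proof}

\subsection{The Shimura datum}

\begin{construction}\label{constr}
The group $\tG$ splits over $K$, so $U$ and its weight spaces have models over $K$. Let $V$ be the $K$-model of $U$, regarded as a $\bQ$-vector space, and put $R=\Res_{K/\bQ}\bG_m$. Define the $\bQ$-group
$$H=\{(g,u)\in G\times\Res_{K/\bQ}\GL_K(V)\ :\ u\text{ maps to }\overline\rho(g)\text{ in }\Res_{K/\bQ}\PGL_K(V)\}.$$
It is a central extension of $G$ by $R$. So it is connected reductive, with $H^{\ad}=G^{\ad}$.

Fix a weight $\beta_0$ of $U$. The preimage $T_H$ of $T$ in $H$ is isomorphic to $T\times R$, where $(t,z)$ acts on the weight space of $\beta$ by the scalar
$$\chi_\beta(t,z)=(\beta-\beta_0)(t)\cdot z.$$
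We view $\chi_\beta$ as a character of $T_H$ through $K\subseteq\Qbar$. The characters of $T_H$ on $V\otimes_{\bQ}\Qbar$ are then the $\sigma\chi_\beta$, for $\sigma\in\Gal(K/\bQ)$.

By Lemma~\ref{lm:cmtype}, the set $\Phi=\{\sigma:t_{\beta_0}(\sigma)=1\}$ is a CM type of $K$. Let $h_\Phi:\mathbb{S}\to R_{\bR}$ be the associated Hodge structure, and put
$$h_H=(h_x,h_\Phi):\mathbb{S}\longrightarrow T_{H,\bR}.$$
It gives $V$ a Hodge structure of weight $-1$. Its Hodge cocharacter $\mu_H$ satisfies
\begin{equation}\label{eq:hodge}
\langle\sigma\chi_\beta,\mu_H\rangle=h_\beta(\sigma)-h_{\beta_0}(\sigma)+t_{\beta_0}(\sigma)=t_\beta(\sigma)\in\{0,1\}.
\end{equation}
So $V$ has type $\{(-1,0),(0,-1)\}$.

The conjugacy class of $h_H$ is a Shimura datum for $H$, and the component of $h_H$ is identified with $\cD^+$. The representation $H_1(A_{\tilde x},\bQ)\oplus V$ is faithful of type $\{(-1,0),(0,-1)\}$, and the connected center of $H$ splits over a CM field. Under these conditions, \cite[Proposition 2.3.2]{Del79} gives a subdatum with the same derived group for which this representation is a Siegel embedding.

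At a small enough level we obtain a connected finite \'etale cover $\cS'=\Gamma'\backslash\cD^+$ of $\cS$, with $\Gamma'\subseteq H^{\der}(\bQ)$, and an abelian scheme $\cB$ over $\cS'$ with homology $V$. Both are defined over $\Qbar$. The generic Mumford--Tate group of $A\times\cB$ lies in $H$, so $\cB$ is a Kuga family. The field $K$ acts on $\cB$ up to isogeny. We write $y\in\cS'(\Qbar)$ for the special point given by $h_H$.
\end{construction}

\subsection{The reduction}\label{sub:reduction}
We prove the first assertion of Theorem~\ref{thm:lift}. Let $k$ be a number field over which $\cS'$, $y$, $\cB$ and the action of $K$ are defined. Take $k$ so large that Theorem~\ref{thm:ST} applies to $A_{\tilde x}\times\cB_y$ and $T_H$. Enlarging $k$ and $q$, we can assume that the residue field of $k$ is $\bF_q$.

The group $\pi_1(\cS'_k)$ is generated by the geometric fundamental group and by the Galois group of the point $y$. So it acts on $V_\ell A\oplus V_\ell\cB$ through $H(\bQ_\ell)$. Decompose
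$$V_\ell\cB\otimes\Qbar_\ell=\bigoplus_{\sigma\in\Gal(K/\bQ)}r'_\sigma$$
under the action of $K$. By the definition of $H$, the representation $r'_\sigma$ acts on $U^\sigma\otimes\Qbar_\ell$ with projectivization $\overline\rho^{\,\sigma}\circ a$. Since $\Gamma'\subseteq H^{\der}(\bQ)$, the character $\det r'_\sigma$ factors through $\Gal(\Qbar/k)$. It can be computed at $y$, so it is unramified at $v$.

Consider the inertia group of $k(\cS')$ at the discrete valuation given by $\cO$. It is killed by $a$, because $a$ is defined on $\sS$. It is also killed by each $\det r'_\sigma$. So it acts on each $r'_\sigma$ by scalars of determinant $1$, and its image is finite. By the criterion of N\'eron--Ogg--Shafarevich (\cite[\S7.4]{BLR90}), the reduction $B'$ exists.

The variety $B'$ is defined over a finite extension of $L$, and $V_\ell B'=V_\ell\cB$. The summand $r':=r'_1$ is therefore a representation of type $U$.

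Let $\gamma'\in T_H(\bQ)$ be the Frobenius at $y$. By Theorem~\ref{thm:ST} and \eqref{eq:hodge}, the Weil $q$-number $\chi_\beta(\gamma')$ has slope function $t_\beta^\natural=s_\beta$. So it equals $\pi_\beta$ up to a root of unity. The values of $\det r$ and $\det r'$ on Frobenius are
$$\prod_\beta\pi_\beta^{\dim U_\beta}\qquad\text{and}\qquad\prod_\beta\chi_\beta(\gamma')^{\dim U_\beta}.$$
By Lemma~\ref{lm:compare}, $r=r'$ on an open subgroup of $\Gal_L$. The isogeny theorem gives $\Hom(B',B_0)\neq0$.

The field $K$ acts on each isotypic component of $B'$, and the Tate module of such a component is free over $K\otimes\bQ_\ell$. So each component contributes a nonzero summand to $r'$. But $r'$ is irreducible on every open subgroup. Hence $B'$ is isotypic, and it is isogenous to a power of $B_0$. \hfill$\square$

\begin{remark}\label{rmk:trivial}
If $U$ is trivial, then $w=0$ and $\cB$ is a constant CM abelian scheme. So $B_0$ is isogenous to an abelian variety defined over $\bF$.
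\end{remark}

\subsection{Endomorphisms}\label{sub:endo}
We prove the second assertion of Theorem~\ref{thm:lift}. Suppose that $B$ is generically ordinary, so that $B_x$ is ordinary. Then $t_\beta^\natural=s_\beta$ takes values in $\{0,1\}$. Hence $t_\beta$ is constant on the cosets of $D$, and $t_\beta=t_\beta^\natural$.

Let $T_1\subseteq\GL(V)$ be the Mumford--Tate group of $\cB_y$. Let $\mu_1$ be its Hodge cocharacter and $\gamma_1\in T_1(\bQ)$ its Frobenius element, after enlarging $k$. The group $X^*(T_1)$ is generated by the $\sigma\chi_\beta$. So \eqref{eq:hodge} shows that $\cG_v$ fixes $\mu_1$.

Suppose that $\chi(\gamma_1)$ is a root of unity for some $\chi\in X^*(T_1)$. By Theorem~\ref{thm:ST}, $\langle\sigma\chi,\mu_1\rangle=0$ for all $\sigma\in\cG$. The conjugates of $\mu_1$ generate $T_1$, so $\chi$ is trivial. Thus every positive power of $\gamma_1$ generates a Zariski dense subgroup of $T_1$.

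Let $H_V\subseteq\GL(V)$ be generated by $T_1$ and the image of $H^{\der}$. The monodromy of $\cB$ over $\cS'_k$ lies in $H_V(\bQ_\ell)$, and the Hodge structures of all fibers of $\cB$ factor through $H_V$. Let $M'\subseteq H_{V,\bQ_\ell}$ be the connected monodromy group of $B'$.

The adjoint group of $H_V$ is a quotient of $G^{\ad}$, and $M'$ surjects onto it by Proposition~\ref{prop:sp}. So $M'$ contains $H_V^{\der}$. The image of $M'$ in $H_V/H_V^{\der}$ contains the image of a positive power of $\gamma_1$, hence that of $T_1$. Therefore $M'=H_{V,\bQ_\ell}$, and
$$\End^0(B')\otimes\bQ_\ell\ \subseteq\ \End_{H_V}(V)\otimes\bQ_\ell\ \subseteq\ \End^0(\cB_\Omega)\otimes\bQ_\ell.$$
So the injective reduction map $\End^0(\cB_\Omega)\to\End^0(B')$ is bijective. \hfill$\square$

\section{Proofs of the main results}\label{sec:proofs}

Let $B$ be an abelian scheme over a connected finite \'etale cover $S'$ of $S$. Its Weil restriction is an abelian scheme over $S$, whose fiber at $\etabar$ has $B_{\etabar}$ as a factor. The Weil restriction is generically ordinary if $B$ is. So \S\ref{sec:mono} and \S\ref{sec:constr} apply to every simple factor of $B_{\etabar}$.

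\subsection{Proof of Theorem~\ref{thm:B}}
Write $B_{\etabar}\sim\prod_iB_i^{n_i}$ with $B_i$ simple. By Corollary~\ref{cor:width} and Theorem~\ref{thm:lift}, there are Kuga families $\cB_i$ whose reductions are isogenous to $B_i^{m_i}$, with $m_i\geq1$. Put $m=\prod_im_i$. Then $\prod_i\cB_i^{n_im/m_i}$ is a Kuga family whose reduction is isogenous to $B_{\etabar}^m$. \hfill$\square$

\subsection{Proof of Theorem~\ref{thm:A}}
Let $(B,\lambda)$ be the polarized abelian scheme given by $f$. We will find a polarized Kuga family whose reduction is isomorphic to $(B,\lambda)_{\etabar}$.

\subsubsection{Lifting the isogeny class}
Write $B_{\etabar}\sim\prod_iB_i^{n_i}$, with the $B_i$ simple and pairwise non-isogenous. By Corollary~\ref{cor:width} and Theorem~\ref{thm:lift}, a power of $B_i$ is isogenous to the reduction of a Kuga family with the same endomorphism algebra. A primitive idempotent of this algebra cuts out a Kuga family $\cB_i$. Its reduction is isogenous to $B_i$, and $\End^0(\cB_{i,\Omega})=\End^0(B_i)$.

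Put $\cB=\prod_i\cB_i^{n_i}$, and let $B'$ be its reduction. Then there is an isogeny $\varphi:B'\to B_{\etabar}$, and $\End^0(\cB_\Omega)=\End^0(B')$.

\subsubsection{Lifting the polarization rationally}
Choose a polarization $\tilde\lambda_0$ of $\cB_\Omega$, with reduction $\lambda_0$. Then $\varphi^*\lambda=\lambda_0\circ b$, where $b\in\End^0(B')$ is fixed by the Rosati involution and has positive eigenvalues. Its lift $\tilde b$ has the same two properties. So $\tilde\lambda=\tilde\lambda_0\circ\tilde b$ is a positive rational multiple of a polarization, and it reduces to $\varphi^*\lambda$.

\subsubsection{Choosing the lattices}
Let $X$ be an abelian scheme over $\cO$ with ordinary special fiber. The connected--\'etale sequence gives an exact sequence
$$0\longrightarrow T^0\longrightarrow T_p(X_\Omega)\longrightarrow T^{\et}\longrightarrow0.$$
Here $T^{\et}$ is the $p$-adic Tate module of $X_{\etabar}$, and $T^0$ is the cocharacter lattice of the formal torus of $X_{\etabar}$, tensored with $\bZ_p(1)$. Both depend functorially on $X_{\etabar}$ alone. Since ordinary $p$-divisible groups over $\etabar$ split, a quasi-isogeny of ordinary abelian varieties over $\etabar$ is an isomorphism once it is one on $T^0$, on $T^{\et}$, and on $T_{\ell'}$ for every prime $\ell'\neq p$.

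Apply this to $\cB$ and invert $p$. We get a subspace $V^0\subseteq V_p(\cB_\Omega)$ with quotient $V^{\et}$. Let $\psi$ be the Weil pairing of $\tilde\lambda$. By Cartier duality, $V^0$ is Lagrangian, and the induced pairing of $V^0$ with $V^{\et}$ is the one defined by $\varphi^*\lambda$ on the special fiber.

Through $\varphi$, the variety $B_{\etabar}$ gives lattices $\Lambda^0\subseteq V^0$ and $\Lambda^{\et}\subseteq V^{\et}$, and lattices $\Lambda_{\ell'}\subseteq V_{\ell'}(\cB_\Omega)$ for $\ell'\neq p$. Choose a Lagrangian complement of $V^0$, identify it with $V^{\et}$, and put
$$\Lambda_p=\Lambda^0\oplus\Lambda^{\et}.$$
Both summands are isotropic. The pairing between them is integral, because $\lambda$ is a polarization of $B$. So $\psi$ is integral on $\Lambda_p$. For the same reason, the Weil pairing of $\tilde\lambda$ is integral on every $\Lambda_{\ell'}$.

These lattices define an abelian variety isogenous to $\cB_\Omega$. It spreads out to a Kuga family $\cB^\dagger$ over a further finite \'etale cover. Since its Weil pairings are integral, $\tilde\lambda$ is a polarization of $\cB^\dagger$. By the choice of the lattices, $\varphi$ induces an isomorphism from the reduction of $(\cB^\dagger,\tilde\lambda)$ to $(B,\lambda)_{\etabar}$. The level structure lifts as well, as $N$ is prime to $p$.

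\subsubsection{Conclusion}
Let $\cZ\subseteq\cS\times\cA_h$ be the special subvariety attached to $\cB^\dagger$ by Lemma~\ref{lm:special}. We have constructed an $\cO$-point of $\sS\times\sA_h$. Its generic fiber lies in $\cZ$, and its special fiber is the generic point of the image of $S'$. So this image lies in the reduction of $\cZ$. It is closed and irreducible of dimension $\dim S=\dim\cZ$. Hence it is an irreducible component. \hfill$\square$

\subsection{Proofs of Theorem~\ref{thm:C} and Corollary~\ref{cor:D}}
Suppose that $G^{\ad}_{\bR}$ has no compact factor, so that $v$ is unmixed. Let $B_0$ be a simple factor as in Theorem~\ref{thm:C}, and let $U$ and $r$ be as in Proposition~\ref{prop:type}. By Remark~\ref{rmk:trivial}, $U$ is nontrivial.

The cocharacter $\mu$ is nontrivial on every simple factor. So every nontrivial irreducible representation has width at least $1$ everywhere. By Corollary~\ref{cor:width}, $U$ has constant width $1$. The width is additive in the highest weight, so $U$ is a fundamental representation.

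We claim that $U$ determines $B_0$ up to isogeny. Fix one point $x$ as in Lemma~\ref{lm:chamber}; the proof of Proposition~\ref{prop:slope} works at any such point. It gives $c=0$ and $s_\beta=h_\beta^\natural$. So the $\pi_\beta$ are determined by $U$, up to roots of unity. By Lemma~\ref{lm:compare}, $U$ determines $r$ on an open subgroup. The claim now follows from the isogeny theorem. This proves Theorem~\ref{thm:C}.

For Corollary~\ref{cor:D}, we list the fundamental representations of width $1$.
\begin{itemize}
\item In the Siegel case, the $j$-th fundamental representation has width $j$. So $U$ is the standard representation.
\item In the Hilbert case, $U$ is the standard representation of one factor $\mathrm{SL}_2$.
\item In the GSpin case, the fundamental representations other than the (half-)spin ones have width $2$. So $U$ is a (half-)spin representation.
\end{itemize}
In each case $U$ occurs in the homology of $A$. So the Tate module of some simple factor of $A_{\etabar}$ contains a representation of type $U$. By the claim, $B_0$ is isogenous to that factor. In the Siegel and Hilbert cases each such $U$ occurs only once, and the same argument as at the end of \S\ref{sub:reduction}, with $F$ in place of $K$, shows that $A_{\etabar}$ is isotypic. So it is simple.

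This gives the required isogeny at $\etabar$. The Galois action on homomorphisms is unramified over $S$, as one sees on Tate modules. So the isogeny is defined over the function field of a finite \'etale cover of $S$. It extends to that cover by \cite[Proposition I.2.7]{FC90}. \hfill$\square$

\appendix
\section{Tameness along the boundary}\label{app}

We treat case (ii) of Setup~\ref{setup}. Here $\sS$ has a smooth projective toroidal compactification whose boundary is a relative normal crossings divisor (\cite{Rap78,Cha90}, \cite[Chapters IV, V]{FC90}). Let $\overline S$ be its special fiber, with boundary $D=\sum D_i$. We can choose it as follows.
\begin{itemize}
\item For a Hilbert modular surface, $D$ is a disjoint union of cycles of smooth rational curves, each of length at least $3$. Its intersection matrix is negative definite.
\item For a Siegel threefold, take the second Voronoi compactification. Each $D_i$ is fibered over a modular curve. The general fiber $C$ is an elliptic curve that meets no other $D_j$, and $D_i\cdot C<0$.
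\end{itemize}
The statements on intersection numbers are classical over $\bC$, and they pass to $\bF$ by flatness.

\begin{proposition}\label{prop:tame}
Every finite \'etale cover of $S$ is tamely ramified along $D$.
\end{proposition}
\begin{proof}
We may assume that the cover is connected and Galois. Let $\varpi:Y\to\overline S$ be the normalization of $\overline S$ in it, and let $D_Y$ be the reduced preimage of $D$. Let $e_i$ and $d_i$ be the ramification index and the exponent of the different over $D_i$. By Dedekind's theorem, $d_i\geq e_i-1$, with equality exactly when the cover is tame over $D_i$. Put
$$\Theta=\sum_i\theta_iD_i,\qquad\theta_i=(d_i-e_i+1)/e_i\geq0.$$
We must show that $\Theta=0$. The ramification formula reads
\begin{equation}\label{eq:ram}
K_Y+D_Y=\varpi^*(K_{\overline S}+D+\Theta).
\end{equation}
In particular $K_Y+D_Y$ is $\bQ$-Cartier. Let $E$ be the normalization of a component of $D_Y$ over $D_i$. By adjunction (\cite[\S4.1]{Kol13}),
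$$(K_Y+D_Y)|_E=K_E+\Delta$$
for an effective $\bQ$-divisor $\Delta$.

\emph{Hilbert modular surfaces.} The curve $D_i$ contains two nodes of $D$. At a point of $E$ over a node, $D_Y$ has a second component, so the pair $(Y,D_Y)$ is not purely log terminal there. By inversion of adjunction for surfaces, which holds in every characteristic (\cite[\S3.3]{Kol13}), the coefficient of $\Delta$ at such a point is at least $1$. Hence $\deg(K_E+\Delta)\geq0$.

On the other hand, $(K_{\overline S}+D)\cdot D_i=0$. So \eqref{eq:ram} gives $\Theta\cdot D_i\geq0$ for all $i$, and therefore $\Theta^2\geq0$. Negative definiteness forces $\Theta=0$.

\emph{Siegel threefolds.} Let $C$ be a general fiber of $D_i$, and let $C'\subseteq E$ be an integral curve over it. The normal surface $E$ is fibered over a curve, and $C'$ is the support of a general fiber of the Stein factorization. So $C'$ lies in the smooth locus of $E$, it is not a component of $\Delta$, and $C'\cdot C'=0$. Since $C'$ dominates an elliptic curve, its arithmetic genus is at least $1$. Thus
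$$(K_E+\Delta)\cdot C'\geq K_E\cdot C'=2p_a(C')-2\geq0.$$
On the other hand, $(K_{\overline S}+D)\cdot C=K_{D_i}\cdot C=0$. So \eqref{eq:ram} gives $\theta_i\,(D_i\cdot C)=\Theta\cdot C\geq0$. As $D_i\cdot C<0$, we get $\theta_i=0$.
\end{proof}

\end{document}
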